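# Uniqueness of constant scalar curvature Kähler metrics on log terminal varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a compact Kähler klt pair, singular cscK metrics in a given Kähler class are unique up to automorphisms. The same holds for all finite energy minimizers of the K-energy, with no regularity assumption. We deduce a Matsushima–Lichnerowicz theorem, and that existence implies coercivity modulo automorphisms. The main step is a rigidity theorem for finite energy geodesics along which the K-energy is affine.

## 1. Introduction

Let $X$ be a connected normal compact Kähler space of dimension $n$. Let $D$ be an effective $\mathbb Q$-divisor, possibly zero, such that $(X,D)$ is klt. Put
$$X^\circ=X_{\rm reg}\setminus\operatorname{supp}D,\qquad G=\operatorname{Aut}^0(X,D),\qquad dd^c=\sqrt{-1}\,\partial\bar\partial .$$
Fix a smooth metric on $-(K_X+D)$, with curvature $\theta$ and adapted probability measure $\mu$. Thus $\operatorname{Ric}\mu=\theta+2\pi[D]$ on $X_{\rm reg}$.

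Let $\omega$ be a Kähler form on $X$, with volume $V$, and put $\bar S=nV^{-1}\int\theta\wedge\omega^{n-1}$. For $\varphi$ in the finite energy space $\mathcal E^1(\omega)$ and a smooth closed $(1,1)$-form $\gamma$, write $\omega_\varphi=\omega+dd^c\varphi$, $\mathrm{MA}(\varphi)=V^{-1}\omega_\varphi^n$, and
$$E(\varphi)=\frac1{(n+1)V}\sum_{k=0}^n\int\varphi\,\omega_\varphi^k\wedge\omega^{n-k},\qquad E^\gamma(\varphi)=\frac1V\sum_{k=0}^{n-1}\int\varphi\,\gamma\wedge\omega_\varphi^k\wedge\omega^{n-1-k}.$$
The K-energy is
$$M(\varphi)=\operatorname{Ent}(\mathrm{MA}(\varphi))+\bar S E(\varphi)-E^\theta(\varphi).$$
Here $\operatorname{Ent}(\rho\mu)=\int\rho\log\rho\,d\mu$, and $\operatorname{Ent}=+\infty$ on measures that are not absolutely continuous.

We call $\omega_\varphi$ a *singular cscK metric* if:

- $\varphi$ is bounded, and $\mathrm{MA}(\varphi)=e^F\mu$ with $F$ bounded;
- on $X^\circ$, $\omega_\varphi$ is a smooth Kähler metric of scalar curvature $\bar S$.

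When $D\neq0$, the bound on $F$ prescribes the cone angles.

### Results

**Theorem A.**

1. If $\varphi_0,\varphi_1$ minimize $M$ on $\mathcal E^1(\omega)$, then $\omega_{\varphi_1}=\exp(\xi)^*\omega_{\varphi_0}$ for some real holomorphic vector field $\xi\in\operatorname{Lie}G$ such that $J\xi$ preserves $\omega_{\varphi_0}$.
2. Every singular cscK metric minimizes $M$.

In particular, singular cscK metrics in $[\omega]$ are unique modulo $G$. If one exists, then every minimizer is a singular cscK metric.

**Theorem B.** Let $(\varphi_t)_{t\in[0,1]}$ be a finite energy geodesic along which $M$ is finite and affine. Suppose that for each $t\in(0,1)$ the density of $\mathrm{MA}(\varphi_t)$ is positive $\mu$-almost everywhere. Then there is $\xi\in\operatorname{Lie}G$ such that
$$\omega_{\varphi_t}=\exp(t\xi+sJ\xi)^*\omega_{\varphi_0}\qquad(t\in[0,1],\ s\in\mathbb R).$$

**Corollary C.** Suppose $M$ has a minimizer $\varphi$.

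1. The stabilizer $K\subset G$ of $\omega_\varphi$ is compact, $G=K\exp(J\mathfrak k)$, and $\operatorname{Lie}G=\mathfrak k+J\mathfrak k$ is a reductive Lie algebra.
2. There are $\delta,C>0$ such that $M(\psi)\ge\delta\inf_{g\in G}d_1(g\cdot\psi,0)-C$ whenever $E(\psi)=0$.

### Previous results

On manifolds, uniqueness is due to Bando–Mabuchi [BM] for Fano Kähler–Einstein metrics. For cscK metrics it is due to Berman–Berndtsson [BB], after work of Chen [C], Donaldson [Do] and others. Uniqueness of finite energy minimizers on manifolds follows from their smoothness [BDL, CC]. Zheng [Z] treated cscK metrics with cone singularities along a smooth divisor in a manifold.

On singular varieties, uniqueness is known for Kähler–Einstein metrics [EGZ, Bn, BBEGZ], and the corresponding coercivity theorem is in [Da]. Uniqueness was recently extended to twisted Kähler–Einstein currents in big classes [LSWZ]. In positive curvature these arguments use the Ding functional, which is not available for cscK metrics.

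For cscK metrics on klt varieties, convexity of $M$ is known [DL, PTT]. Coercivity implies existence under extra hypotheses on the singularities [PTT, BJT, PT], and, by a recent preprint of Liu [Liu], on every polarized klt variety. To my knowledge, uniqueness and the converse implication were open, already for projective $X$ and $D=0$.

The definition of a singular cscK metric in [Liu] omits the bound on $F$, but the metrics constructed there are minimizers, so Theorem A(1) applies to them. Combining [Liu] with Corollary C gives Tian's properness conjecture for polarized klt varieties: a minimizing cscK metric exists if and only if $M$ is coercive modulo $G$.

Theorem B is new even for smooth $X$. Its conclusion was known for regular geodesics, and for $C^{1,1}$ geodesics between nondegenerate minimizers [L2]; see [L3] for further partial results. Berman's example on $\mathbb P^1$ [B1] shows that the positivity hypothesis cannot be dropped. We do not address whether it is automatic for arbitrary smooth endpoints.

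### Method

We follow the idea of Long Li's proof [L1] of the Bando–Mabuchi theorem. One applies the Bochner formula on smooth $\varepsilon$-geodesics, lets $\varepsilon\to0$, and turns the vanishing of the second variation into a time-independent holomorphic vector field. The obstacle is that the metrics along the geodesic may degenerate.

We remove this obstacle by changing the geodesic. The $\varepsilon$-geodesic computation shows that, in the equality case, solving an Aubin–Yau equation at each time produces *another geodesic in the equality case*, in the class $[\omega-\theta]$. This operation gains two derivatives. After six iterations the Bochner formula applies classically on $X^\circ$.

The modified entropy in Section 4 is a variant of the truncations in [BB, CLP, L2]. The Aubin–Yau equation was used as a regularization in [B2], and to approximate the K-energy in [DZ]. Proposition 4.2(b) is a form of Schumacher's positivity theorem [S].

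## 2. Standard facts

Fix a projective log resolution $\pi:Y\to X$ which is an isomorphism over $X^\circ$, with $Y\setminus X^\circ=\bigcup D_k$. Fix a Kähler form $\omega_Y$ on $Y$. We omit pullbacks by $\pi$. Then
$$\mu=e^\sigma\nu,\qquad\sigma=\sum a_k\log|s_k|^2,\qquad\operatorname{Ric}\nu=\theta-\sum a_k\Theta_k .$$
Here $\nu$ is a smooth volume form, $s_k$ defines $D_k$, and $\Theta_k$ is the curvature of a smooth metric on $\mathcal O(D_k)$. All $a_k>-1$, so $e^\sigma\in L^{p_0}(\nu)$ for some $p_0>1$. Since $D$ is effective, $a_k>0$ only if $D_k$ is exceptional.

There is $C_0$ with $-C_0\omega\le\theta\le C_0\omega$. Multiplying $(\omega,\varphi)$ by a positive constant does not change $\mathrm{MA}(\varphi)$ or $M(\varphi)$. A subscript on $\mathrm{MA}$, $E$ or $M$ indicates a reference form other than $\omega$.

For (P1)–(P4) see [EGZ, BEGZ, BBEGZ, DG, DDL, PTT].

**(P1)** If $\varphi_j\to\varphi$ in the $d_1$ metric, then $E$ and $E^\theta$ converge, and $\mathrm{MA}$ converges weakly. Moreover $\varphi_j\to\varphi$ and $e^{-\varphi_j}\to e^{-\varphi}$ in $L^p(\mu)$ for every $p<\infty$. The functionals $\sup$ and $E^\theta$ are bounded on $d_1$-bounded sets. If $\gamma\ge0$, then $E^\gamma$ is increasing. Finally,
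$$\int(\varphi-\psi)\,\mathrm{MA}(\varphi)\le E(\varphi)-E(\psi)\le\int(\varphi-\psi)\,\mathrm{MA}(\psi).\tag{2.1}$$

**(P2)** A probability measure of finite entropy equals $\mathrm{MA}(\varphi)$ for a unique $\varphi\in\mathcal E^1$ with $\sup\varphi=0$. The set of such $\varphi$ with entropy at most $C$ is $d_1$-compact. Hence weak convergence of measures with bounded entropy implies $d_1$-convergence of the normalized potentials, and $M$ is lower semicontinuous. An $L^2(\mu)$ bound on the density bounds $\operatorname{osc}\varphi$.

**(P3)** If $m\ne0$ has density in $L^p(\nu)$ for some $p>1$, and $a>0$, then $\mathrm{MA}(u)=e^{au}m$ has a unique solution in $\mathcal E^1$. It is bounded and dominates every bounded subsolution. This also holds in Kähler classes on $Y$. For $\varphi,\psi\in\mathcal E^1$,
$$\mathrm{MA}(\max(\varphi,\psi))\ge 1_{\{\varphi\ge\psi\}}\mathrm{MA}(\varphi)+1_{\{\varphi<\psi\}}\mathrm{MA}(\psi).\tag{2.2}$$

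**(P4)** Write $t=\tau+\bar\tau$. The geodesic from $\varphi_0$ to $\varphi_1$ is the largest path with boundary values at most $\varphi_0,\varphi_1$ for which $\Omega=\omega+dd^c\varphi\ge0$ in the variables $(x,\tau)$. It is a $d_1$-geodesic, it depends $d_1$-continuously on its endpoints, and $E$ is affine along it. If the endpoints are bounded, then $\Omega^{n+1}=0$ and $|\varphi_t-\varphi_{t'}|\le|t-t'|\,\|\varphi_1-\varphi_0\|_\infty$.

**(P5)** Let $\alpha$ be Kähler on $X$. Suppose $\mathrm{MA}_\alpha(u)=e^{u-\varphi}\mu$, where $u$ is $\alpha$-psh, $\varphi$ is $\omega$-psh, and $|u|,|\varphi|\le C$. Then on each compact subset of $X^\circ$,
$$A^{-1}\alpha\le\alpha+dd^cu\le A\alpha,$$
where $A$ depends only on $C$, the subset and the background data. The upper bound is [BBEGZ, Appendix B], and the lower bound then follows from the equation. If $\varphi$ is also locally bounded in $C^{l,1/2}$ with $l\ge1$, then $u$ is locally bounded in $C^{l+2,1/2}$, by [W] and Schauder estimates.

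**(P6)** We use Ioffe's theorem [I] on a finite measure space. Let $\Phi(y,z)\ge0$ be lower semicontinuous and convex in $z$. If $y_j\to y$ in $L^1$ and $z_j\to z$ weakly in $L^1$, then $\int\Phi(y,z)\le\liminf\int\Phi(y_j,z_j)$.

## 3. The Bochner formula on $\varepsilon$-geodesics

Let $\varphi_t$ be a smooth path of Kähler potentials for a Kähler form $\omega'$ on $Y$. Write $\omega_t=\sqrt{-1}\,g_{a\bar b}\,dz^a\wedge d\bar z^b$ for the metrics, and $\operatorname{tr}$, $\Delta$ for their trace and Laplacian. Put $\Omega=\omega'+dd^c\varphi$ on the product of $Y$ with the strip, and
$$Z=g^{a\bar b}\dot\varphi_{\bar b}\,\partial_a,\qquad W=\partial_\tau-Z,\qquad c=\ddot\varphi-|\bar\partial\dot\varphi|^2=\Omega(W,\bar W).$$
We identify real $(1,1)$-forms with Hermitian forms. Define
$$\Lambda\gamma=\gamma(W,\bar W)+c\operatorname{tr}\gamma,\qquad Lf=\Lambda(dd^cf).$$
Then
$$\gamma\wedge\Omega^n=(\Lambda\gamma)\,\omega_t^n\wedge\sqrt{-1}\,d\tau\wedge d\bar\tau,\qquad\Lambda\Omega=(n+1)c.\tag{3.1}$$
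Integration along the fibres gives
$$\frac{d^2}{dt^2}\int f\,\mathrm{MA}(\varphi_t)=\int Lf\,\mathrm{MA}(\varphi_t),\qquad\frac{d^2}{dt^2}E^\gamma(\varphi_t)=\int\Lambda\gamma\,\mathrm{MA}(\varphi_t).\tag{3.2}$$

We also have the local identity
$$(dd^c\log\det g)(W,\bar W)=|\bar\partial Z|^2+\Delta c.\tag{3.3}$$
Indeed, the left side equals
$$\Delta\ddot\varphi-|\partial\bar\partial\dot\varphi|^2-2\operatorname{Re}Z(\Delta\dot\varphi)-\operatorname{Ric}(Z,\bar Z),$$
while the Bochner formula reads
$$\Delta|\bar\partial\dot\varphi|^2=|\bar\partial Z|^2+|\partial\bar\partial\dot\varphi|^2+2\operatorname{Re}Z(\Delta\dot\varphi)+\operatorname{Ric}(Z,\bar Z).$$

An *$\varepsilon$-geodesic* is a path with $c\,\mathrm{MA}(\varphi_t)=\varepsilon\nu$. By [C], any two smooth Kähler potentials are joined by a smooth $\varepsilon$-geodesic. As $\varepsilon\to0$, the forms $\Omega$ stay bounded and the paths converge uniformly to the geodesic.

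**Lemma 3.1.** Let $\mu'$ be a smooth volume form on $Y$. Along an $\varepsilon$-geodesic, $h=\log(\mathrm{MA}(\varphi_t)/\mu')$ satisfies
$$Lh\ge\Lambda\operatorname{Ric}\mu'-c\operatorname{tr}\operatorname{Ric}\nu.$$

*Proof.* The quantity $Lh-\Lambda\operatorname{Ric}\mu'$ does not depend on $\mu'$, so take $\mu'=\nu$. Then $c=\varepsilon e^{-h}$, so $\Delta c+c\Delta h=c|\bar\partial h|^2$. By (3.3),
$$Lh=|\bar\partial Z|^2+c|\bar\partial h|^2+(\operatorname{Ric}\nu)(W,\bar W).\qquad\square$$

## 4. Comparing a geodesic with its transform

In this section $\alpha=\omega-\theta$ is assumed to be Kähler. For $\varphi\in\mathcal E^1(\omega)$, use (P1) and (P3) to define a bounded $\alpha$-psh function $T\varphi$ by
$$\mathrm{MA}_\alpha(T\varphi)=e^{T\varphi-\varphi}\mu .$$

**Lemma 4.1.** If $\varphi_j\to\varphi$ in $d_1$, then the $T\varphi_j$ are uniformly bounded and converge to $T\varphi$ in $d_1$.

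*Proof.* Put $u_j=T\varphi_j$, so that $\int e^{u_j-\varphi_j}d\mu=1$. Jensen's inequality gives $\int u_j\,d\mu\le\int\varphi_j\,d\mu$, which bounds $\sup u_j$ above. Also $\sup u_j\ge-\log\int e^{-\varphi_j}d\mu$. By (P1) the densities are bounded in $L^2(\mu)$. By (P2) the $u_j$ are uniformly bounded and $d_1$-precompact. Every limit solves the equation defining $T\varphi$. $\square$

The *chord* of a function $f$ on $[0,1]$ is $(1-t)f(0)+tf(1)$.

**Proposition 4.2.** Let $\varphi_t$ be a geodesic whose endpoints have finite entropy. Let $u_t$ be the geodesic in $\mathcal E^1(\alpha)$ from $T\varphi_0$ to $T\varphi_1$, and put $w_t=u_t-\varphi_t$. Then $\mathrm{MA}(\varphi_t)=\rho_t\mu$ has finite entropy, and the following hold.

(a) For every $\lambda>0$, the function
$$A(t)=\int\rho_t\log(\rho_t+\lambda e^{w_t})\,d\mu-E^\theta(\varphi_t)$$
lies below its chord.

(b) $\mathrm{MA}_\alpha(u_t)\le e^{w_t}\mu$ for all $t$.

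(c) The function $N(t)=\int w_t\,\mathrm{MA}_\alpha(u_t)-E_\alpha^\theta(u_t)$ lies above its chord.

We will use the identity
$$A(t)+\bar SE(\varphi_t)=M(\varphi_t)+\int_{\{\rho_t>0\}}\rho_t\log\Big(1+\frac{\lambda e^{w_t}}{\rho_t}\Big)d\mu,\tag{4.1}$$
in which the last integrand lies between $0$ and $\lambda e^{w_t}$.

*Proof.* Fix $\lambda$. In Steps 1–4 we assume that $\rho_0,\rho_1$ are bounded. Then $\varphi_i,u_i$ $(i=0,1)$ are bounded, and their Monge–Ampère measures have bounded $\mu$-densities.

**Step 1: smoothing the geodesics.** Put $\omega^j=\omega+j^{-1}\omega_Y$, and solve
$$(\omega^j+dd^c\psi_i^j)^n=e^{\psi^j_i-\varphi_i}\,\omega_{\varphi_i}^n .$$
By (P3), $\psi^j_i\ge\psi_i^{j+1}\ge\varphi_i$. The limit solves the corresponding equation for $\omega$, so it equals $\varphi_i$. By the envelope description in (P4), the $\omega^j$-geodesics $\psi_t^j$ decrease to $\varphi_t$.

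The $\nu$-densities of $\mathrm{MA}(\psi^j_i)$ converge in $L^{p_0}$ to that of $\mathrm{MA}(\varphi_i)$. Approximate them by smooth positive densities. Yau's theorem and Kołodziej's stability theorem [Ko] give smooth $\omega^j$-Kähler potentials $\varphi_i^j$ with $|\varphi^j_i-\psi^j_i|\le1/j$, whose densities have the same $L^{p_0}$ limit.

Join these by an $\varepsilon_j$-geodesic $\varphi_t^j$. We take $\varepsilon_j$ small enough that $|\varphi^j_t-\psi_t^j|\le2/j$, and will decrease it further in Step 3. Construct $u_t^j$ in the same way, with reference form $\omega^j-\theta$.

The functions $\varphi^j_t,u^j_t$ are uniformly bounded, and $w_t^j=u_t^j-\varphi_t^j$ tends to $w_t$ pointwise. Up to uniformly small errors, both sequences are decreasing. By Bedford–Taylor theory their Monge–Ampère measures, their energies $E^\theta$, and the integrals $\int w^j_t\,\mathrm{MA}(u^j_t)$ all converge. On the product,
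$$dd^cw^j=\Omega_{u^j}-\Omega_{\varphi^j}+\theta.\tag{4.2}$$

**Step 2: smoothing the measure.** For $\eta>0$ put
$$\sigma_\eta=\sum a_k\log(|s_k|^2+\eta),\qquad\mu_\eta=e^{\sigma_\eta}\nu,$$
$$\beta_k=\Theta_k+dd^c\log(|s_k|^2+\eta)\ \ge\ \frac{\eta}{|s_k|^2+\eta}\,\Theta_k.$$
Then $\operatorname{Ric}\mu_\eta=\theta-\sum a_k\beta_k$. Set
$$\beta=\sum_{a_k>0}a_k\beta_k,\qquad b=C\sum_k\frac\eta{|s_k|^2+\eta},\qquad\Gamma=\beta+b\,\omega_Y.$$
For a large fixed $C$,
$$\Gamma\ge0,\qquad\operatorname{Ric}\mu_\eta\ge\theta-\Gamma.\tag{4.3}$$

Let $r_j(t)=\int\Lambda\Gamma\,\mathrm{MA}(\varphi^j_t)$, and let $R_j$ solve $R_j''=-r_j$ with $R_j(0)=R_j(1)=0$. We claim that $\eta=\eta_j\to0$ can be chosen, independently of $\varepsilon_j$, so that $R_j\to0$ uniformly.

By (3.1) and the bound on $\Omega$, the term $b\,\omega_Y$ contributes at most $C_j\int b\,d\nu$ to $R_j$, with $C_j$ independent of $\varepsilon_j$ and $\eta$. By (3.2), the term $\beta$ contributes the chord of $E^\beta(\varphi_t^j)$ minus $E^\beta(\varphi_t^j)$. Since $\pm\beta\le\beta+2b\,\omega_Y$ and the potentials are uniformly bounded,
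$$|E^\beta(\varphi^j_t)|\le C\int\beta\wedge(\omega^j)^{n-1}+C_j\int b\,d\nu .$$
The first integral is cohomological. It is $O(1/j)$, because $\int_{D_k}\omega^{n-1}=0$ for exceptional $D_k$. Since $\int b\,d\nu\to0$ as $\eta\to0$, the claim follows.

Choose $\eta_j$ so that the same holds for the analogous quantities $\tilde r_j,\tilde R_j$ along $u^j$. Write $\mu_j,\sigma_j$ for $\mu_{\eta_j},\sigma_{\eta_j}$. From now on $C_j$ may depend on $\eta_j$ and $\lambda$, but not on $\varepsilon_j$.

**Step 3: three differential inequalities.** First work along $\varphi^j$. Put
$$h=\log\frac{\mathrm{MA}(\varphi^j_t)}{\mu_j},\qquad P=\log(e^h+\lambda e^{w^j}),\qquad p=e^{h-P}\in(0,1).$$
Since $P$ is a convex function of $(h,w^j)$, we have $LP\ge pLh+(1-p)Lw^j$. By (4.2), $Lw^j\ge\Lambda\theta-(n+1)c$. With Lemma 3.1 and (4.3), this gives
$$LP-\Lambda\theta\ge-\Lambda\Gamma-(n+1)c-Cpc\operatorname{tr}\omega_Y .$$
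The $\varepsilon$-geodesic equation gives
$$pc\le\lambda^{-1}e^{-w^j}ce^h=\lambda^{-1}\varepsilon_je^{-w^j-\sigma_j}\le C_j\varepsilon_j .$$
Also $\int c\,\mathrm{MA}(\varphi^j_t)=\varepsilon_j\nu(Y)$, and $\int\operatorname{tr}\omega_Y\,\mathrm{MA}(\varphi^j_t)$ is cohomological. Hence $A_j(t)=\int P\,\mathrm{MA}(\varphi^j_t)-E^\theta(\varphi^j_t)$ satisfies
$$A_j''\ge-r_j-C_j\varepsilon_j.\tag{4.4}$$

Now take $L,\Lambda,c$ along $u^j$, and put $\tilde h=\log(\mathrm{MA}(u^j_t)/\mu_j)$. This time (4.2) gives $Lw^j\le\Lambda\theta+(n+1)c$. So $N_j(t)=\int w^j_t\,\mathrm{MA}(u_t^j)-E^\theta(u^j_t)$ satisfies
$$N_j''\le C\varepsilon_j.\tag{4.5}$$

Fix a smooth convex function $\kappa$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and has $\kappa'\le1$. Then
$$L\kappa(\tilde h-w^j)\ge\kappa'\cdot(L\tilde h-Lw^j)\ge-\Lambda\Gamma-(n+1)c-C\kappa' c\operatorname{tr}\omega_Y .$$
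Since $\kappa'(x)\le e^x$, we again have $\kappa'c\le C_j\varepsilon_j$. So $B_j(t)=\int\kappa(\tilde h-w^j)\,\mathrm{MA}(u^j_t)$ satisfies
$$B_j''\ge-\tilde r_j-C_j\varepsilon_j.\tag{4.6}$$

Choose $\varepsilon_j$ with $C_j\varepsilon_j\to0$. By Step 2, up to errors tending to zero, $A_j$ and $B_j$ lie below their chords and $N_j$ lies above its chord.

**Step 4: the limit.** By Step 1, $N_j\to N$, which proves (c).

Let $f_j$ denote the $\nu$-density of the Monge–Ampère measure occurring in $A_j$ or $B_j$. At $t=0,1$, the $f_j$ converge in $L^{p_0}$. The integrands with respect to $\nu$ converge in measure, and are bounded in absolute value by $f_j(\log^+f_j+|\sigma_j|+C)$. This is bounded in some $L^q$ with $q>1$. Hence $A_j(i)\to A(i)$. Likewise $B_j(i)\to0$, because $\mathrm{MA}_\alpha(u_i)=e^{w_i}\mu$.

It follows that $B_j(t)\to0$ for every $t$. For each $a>0$ we have $(1-e^{-x})_+\le a+\kappa(x)/\kappa(a)$. So the mass of $(\mathrm{MA}(u^j_t)-e^{w^j_t}\mu_j)_+$ tends to zero, which proves (b).

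For (a), fix $t$. The upper bound on $A_j(t)$ bounds $\int f_j\log(f_je^{-\sigma_j})\,d\nu$. Since $e^{\sigma_j}\to e^\sigma$ in $L^1$, the $f_j$ are uniformly integrable. So they converge weakly in $L^1$ to the density of $\mathrm{MA}(\varphi_t)$. Apply (P6) to
$$\Phi(\sigma,w,f)=f\log(fe^{-\sigma}+\lambda e^w)+e^\sigma\qquad(f\ge0),$$
which is nonnegative and convex in $f$. We get $A(t)\le\liminf A_j(t)$, which proves (a).

**Step 5: general endpoints.** Let $\varphi_i^l$ have density proportional to $\min(\rho_i,l)$, with $\sup\varphi^l_i=\sup\varphi_i$. The densities converge in $L^1$ and the entropies converge. By (P2), $\varphi_i^l\to\varphi_i$ in $d_1$.

By Lemma 4.1 and (P4), $\varphi^l_t\to\varphi_t$ and $u^l_t\to u_t$ in $d_1$, with $u^l_t$ uniformly bounded. Thus $w^l_t$ and $e^{w_t^l}$ converge in $L^2(\mu)$, and (b) passes to the limit.

By (b), the densities of $\mathrm{MA}_\alpha(u^l_t)$ are bounded in $L^2(\mu)$, so they converge weakly there. Hence (c) passes to the limit.

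In (a), the endpoint values converge by (4.1). At interior times the entropies are bounded, and (P6) applies as in Step 4. $\square$

Letting $\lambda\to0$ in (a) and using (4.1) recovers the convexity of $M$ along geodesics. By scaling, this holds in every Kähler class.

## 5. Proof of Theorem B

Call a geodesic *flat* if it satisfies the hypotheses of Theorem B.

**Proposition 5.1.** If $\alpha=\omega-\theta$ is Kähler and $\varphi_t$ is flat, then $t\mapsto T\varphi_t$ is a bounded flat geodesic in $\mathcal E^1(\alpha)$.

*Proof.* Use the notation of Proposition 4.2. Since $M$ and $E$ are affine along $\varphi_t$, part (a) and (4.1) give
$$\frac1\lambda\int_{\{\rho_t>0\}}\rho_t\log\Big(1+\frac{\lambda e^{w_t}}{\rho_t}\Big)d\mu\le(1-t)\int e^{w_0}d\mu+t\int e^{w_1}d\mu=1 .$$
Let $\lambda\to0$. For $0<t<1$ we have $\rho_t>0$ almost everywhere, so Fatou's lemma gives $\int e^{w_t}d\mu\le1$. But $\mathrm{MA}_\alpha(u_t)$ is a probability measure, so equality holds in (b). Thus $u_t=T\varphi_t$, and its density is positive almost everywhere.

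It follows that $M_\alpha(u_t)=N(t)+\bar S_\alpha E_\alpha(u_t)$. This function lies above its chord by (c), and below it by convexity. So it is affine. $\square$

Now let $\varphi_t$ be flat. Rescale so that $\omega-k\theta$ is Kähler for $0\le k\le6$. Iterating Proposition 5.1 gives flat geodesics $\varphi^{(k)}_t\in\mathcal E^1(\omega-k\theta)$, bounded for $k\ge1$, with $\varphi^{(0)}_t=\varphi_t$ and
$$\mathrm{MA}(\varphi^{(k)}_t)=e^{\varphi^{(k)}_t-\varphi^{(k-1)}_t}\mu\qquad(1\le k\le6).\tag{5.1}$$
Write $\omega^{(k)}_t$ for the corresponding currents.

**Regularity in space.** All estimates here are local on $X^\circ$ and uniform in $t$. By (P5), $\omega^{(k)}_t$ is comparable to $\omega$ for $k\ge2$. In particular $\varphi^{(2)}_t$ is bounded in $C^{1,1/2}$. By (P5) and induction, $\varphi^{(k)}_t$ is bounded in $C^{2k-3,1/2}$ for $k\ge 2$.

**Regularity in time.** By (P4), the quotients $q_k=(\varphi^{(k)}_t-\varphi^{(k)}_{t'})/(t-t')$ are uniformly bounded for $k\ge1$. For $k\ge3$, subtracting the logarithms of (5.1) at the two times gives
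$$A^{a\bar b}(q_k)_{a\bar b}=q_k-q_{k-1}.$$
Here $(A^{a\bar b})$ is the average of the inverse matrices along the segment from $\omega^{(k)}_{t'}$ to $\omega^{(k)}_t$. It is uniformly elliptic and bounded in $C^{2k-5,1/2}$. Interior $W^{2,p}$ estimates bound $q_3$ in $C^{1,1/2}$. Schauder estimates then bound $q_k$ in $C^{2k-5,1/2}$.

Put $u=\varphi^{(6)}$ and $\alpha_t=\omega^{(6)}_t$, and use the notation of Section 3 for $u$. We have shown that $t\mapsto u_t$ is Lipschitz with values in $C^{7,1/2}_{\rm loc}$.

Mollify a local potential of $\Omega_u$. The fibre metrics converge locally uniformly, the mixed derivatives converge in $L^2_{\rm loc}$, and the second time derivatives converge weakly as measures. By (3.1) and Bedford–Taylor continuity, the equation $\Omega_u^{n+1}=0$ becomes
$$\ddot u=g^{a\bar b}\dot u_a\dot u_{\bar b}\tag{5.2}$$
in the sense of distributions. The right side is bounded in $C^{6,1/2}_{\rm loc}$, so $\dot u$ is Lipschitz in $t$ with values in that space. Using (5.2) again, $t\mapsto u_t$ is $C^2$ on $(0,1)$ with values in $C^4_{\rm loc}(X^\circ)$. By (5.1), $\varphi^{(5)}$ is $C^2$ on $X^\circ\times(0,1)$.

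**The vector field.** Identity (3.3) now applies to $u$ classically, with $c=0$. By (5.1), $dd^c\log\det g=\Omega_u-\Omega_{\varphi^{(5)}}$. Therefore
$$|\bar\partial Z|^2=-\Omega_{\varphi^{(5)}}(W,\bar W)\le0 .$$
So $Z$ is holomorphic on $X^\circ$ for each $t$. Differentiate $g_{a\bar b}Z^a=\dot u_{\bar b}$ in $t$, and use $\ddot u=Z^a\dot u_a$:
$$g_{a\bar b}\dot Z^a=\ddot u_{\bar b}-\dot u_{a\bar b}Z^a=\dot u_a\,\partial_{\bar b}Z^a=0 .$$
Thus $Z$ is independent of $t$.

**Extension to $X$.** Since $u$ is bounded, $\omega\wedge\Omega_u^n$ has locally finite mass on the product of $Y$ with the open strip. By (3.1) and (5.1), $\int_{X^\circ}|Z|^2_\omega\,d\mu<\infty$. As $D$ is effective, $\mu$ locally dominates a smooth volume form on $X_{\rm reg}$. So $Z\in L^2_{\rm loc}(X_{\rm reg})$, and $Z$ extends holomorphically across $D$.

By normality, $Z$ extends to a derivation of $\mathcal O_X$. Hence $\xi=\operatorname{Re}Z$ and $J\xi$ generate commuting flows of automorphisms of $X$ [Ka]. These preserve $X_{\rm reg}$.

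Let $U_t$ be a bounded local potential of $\alpha_t$ on $X_{\rm reg}$. The function $ZU_t-\dot u_t$ is holomorphic off $D$. It lies in $L^2_{\rm loc}$, because bounded psh functions have $L^2_{\rm loc}$ gradients. So it is holomorphic across $D$, and
$$\mathcal L_Z\alpha_t=dd^c\dot u_t=\partial_t\alpha_t$$
as currents on $X_{\rm reg}$. The right side is real, so $\mathcal L_\xi\alpha_t=\partial_t\alpha_t$ and $\mathcal L_{J\xi}\alpha_t=0$. Therefore $f=\exp(t\xi+sJ\xi)$ satisfies $f^*\alpha_0=\alpha_t$.

**Descent.** By (5.1), on $X_{\rm reg}$ we have
$$\omega_t^{(k-1)}+2\pi[D]=\omega^{(k)}_t+\operatorname{Ric}\big((\omega^{(k)}_t)^n\big).$$
So $f^*\omega^{(k)}_0=\omega^{(k)}_t$ implies
$$f^*\big(\omega_0^{(k-1)}+2\pi[D]\big)=\omega_t^{(k-1)}+2\pi[D].$$
Take $k=6$. Currents with bounded potentials put no mass on divisors, so $f^*D=D$. Thus $\xi\in\operatorname{Lie}G$. Descending induction on $k$ gives $f^*\omega_{\varphi_0}=\omega_{\varphi_t}$. This proves Theorem B. $\square$

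## 6. Proof of Theorem A(1)

**Proposition 6.1.** If $\varphi$ minimizes $M$, then $m=\mathrm{MA}(\varphi)$ has positive density almost everywhere.

*Proof.* Normalize $\sup\varphi=0$. Let $\mu'=e^{-C_0\varphi}\mu$, whose density lies in every $L^p(\mu)$, $p<\infty$. Write $m=r\mu'$, and suppose that $B=\{r=0\}$ has positive measure. For $0<\ell<1$ put $m_\ell=m+\ell1_B\mu'$.

*A competitor.* We first find $\psi\in\mathcal E^1$ with
$$\mathrm{MA}(\psi)=e^{\min(\psi-\varphi,\,0)}m_\ell.\tag{6.1}$$
Let $\mathcal C$ be the set of $\omega$-psh functions $v$ with $\int v\,d\mu=0$. It is convex and $L^1$-compact. For $v\in\mathcal C$, the mass of $e^{\min(v+a-\varphi,0)}m_\ell$ is continuous in $(v,a)$. As $a$ increases, it goes from $0$ to $m_\ell(X)>1$, and it is strictly increasing while below $m_\ell(X)$. So it equals $1$ for a unique $a=a(v)$, which is continuous in $v$.

The resulting probability measures depend continuously on $v$. They are dominated by $m_\ell$, so they have bounded entropy. By (P2), their potentials define a continuous map $\mathcal C\to\mathcal C$. Schauder's theorem gives a fixed point $v$, and $\psi=v+a(v)$ solves (6.1).

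By (2.2), $\mathrm{MA}(\max(\varphi,\psi))\ge m$. Both are probability measures, so $\max(\varphi,\psi)=\varphi+a$ for a constant $a\ge0$. If $a>0$, then $\psi=\varphi+a$, and (6.1) gives $\mathrm{MA}(\psi)=m_\ell$, which has the wrong mass. Hence $x:=\varphi-\psi\ge0$, and
$$\tilde m:=\mathrm{MA}(\psi)=\tilde r\mu',\qquad\tilde r=e^{-x}(r+\ell1_B).$$

Let $\ell\to0$. Since $\tilde m\le m_\ell$, we have $\tilde m\to m$ in total variation, with bounded entropy. By (P2), $\psi-\sup\psi\to\varphi$. Also $\int e^{-x}dm\to1$, so $x\to0$ in $m$-measure, which forces $\sup\psi\to0$. Thus $x\to0$ in $\mu'$-measure.

*The energy terms.* By (2.1), $0\le E(\varphi)-E(\psi)\le\int x\,d\tilde m$. The functional $E^{C_0\omega-\theta}$ is increasing, and $E^\omega(\varphi)=(n+1)E(\varphi)-\int\varphi\,\mathrm{MA}(\varphi)$. Hence
$$E^\theta(\varphi)-E^\theta(\psi)\le C_0\big(E^\omega(\varphi)-E^\omega(\psi)\big)\le nC_0\int x\,d\tilde m+C_0\int\varphi\,d(\tilde m-m).$$
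Put $C_1=nC_0+|\bar S|$ and $H(y)=y\log(y/\ell)-y$. Since $m$ and $\tilde m$ have equal mass,
$$0\le M(\psi)-M(\varphi)\le\int Q\,d\mu',\qquad Q=H(\tilde r)-H(r)+C_1x\tilde r.\tag{6.2}$$

*The contradiction.* On $B$,
$$Q/\ell=e^{-x}\big((C_1-1)x-1\big),$$
which is bounded and tends to $-1$ in measure. Off $B$, use $xe^{-x}\le1-e^{-x}$ and $\sup_{y>0}y(1+C_1-\log y)=e^{C_1}$ to get
$$Q\le(1-e^{-x})\,r\,\big(1+C_1-\log(r/\ell)\big)\le\ell e^{C_1}(1-e^{-x}).$$
Divide (6.2) by $\ell$ and let $\ell\to0$. We obtain $0\le-\mu'(B)$, a contradiction. $\square$

Now join two minimizers by a geodesic. By convexity, it consists of minimizers. By Proposition 6.1 it is flat, so Theorem B gives Theorem A(1). $\square$

## 7. Proof of Theorem A(2)

For small $s>0$ put $\omega_s=\omega-s\theta$, and write $V_s,\mathrm{MA}_s,E_s$ for the associated objects. Define $T_s\varphi$ and $\mathcal F_s$ by
$$\mathrm{MA}_s(T_s\varphi)=e^{(T_s\varphi-\varphi)/s}\mu,\qquad\mathcal F_s(\varphi)=\frac{E_s(T_s\varphi)-E(\varphi)}s .$$
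Up to scaling, $T_s$ is the transform $T$ for the form $\omega/s$.

**Lemma 7.1.** If $m=\mathrm{MA}(\varphi)=\rho\mu$ with $\log\rho$ bounded, then $\mathcal F_s(\varphi)\to M(\varphi)$ as $s\to0$.

*Proof.* The potential $\varphi$ is bounded. Put $u=T_s\varphi$, $w=(u-\varphi)/s$ and $\varphi'=(1-C_0s)\varphi$.

The function $\varphi'$ is $\omega_s$-psh, and $\mathrm{MA}_s(\varphi')\ge(1-O(s))m$. So $\varphi'-Cs$ is a subsolution of the equation for $u$, and $w\ge-C$.

Similarly $u'=u/(1+C_0s)$ is $\omega$-psh, and $\mathrm{MA}(u')\ge e^{a(u'-\varphi)-C}m$ with $a=(1+C_0s)/s$. By (P3), $u'\le\varphi+C/a$, so $w\le C$. In particular $u\to\varphi$ uniformly.

By (2.1),
$$\int(w+C_0\varphi)e^w\,d\mu\le\frac{E_s(u)-E_s(\varphi')}s\le\int(w+C_0\varphi)\,\mathrm{MA}_s(\varphi').$$
On the left, $e^w\to\rho$ weakly-$*$ in $L^\infty$, and entropy is lower semicontinuous. On the right, $\mathrm{MA}_s(\varphi')\to m$ in total variation, and $\int w\,dm\le\operatorname{Ent}(m)$ by Jensen's inequality. So the middle term tends to $\operatorname{Ent}(m)+C_0\int\varphi\,dm$.

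Finally, $V_sE_s(\varphi')$ is a polynomial in $s$, and $V_s=V(1-s\bar S+O(s^2))$. Differentiating at $s=0$ gives
$$\frac{E_s(\varphi')-E(\varphi)}s\longrightarrow\bar SE(\varphi)-E^\theta(\varphi)-C_0\int\varphi\,dm .$$
Adding the two limits proves the lemma. $\square$

**Lemma 7.2.** Let $\omega_{\varphi_0}$ be a singular cscK metric, with $\mathrm{MA}(\varphi_0)=e^F\mu$. Put $u_0=T_s\varphi_0$ and $w_0=(u_0-\varphi_0)/s$. Then $\|e^{w_0}-e^F\|_{L^1(\mu)}\le Cs^2$.

*Proof.* By (P5), $u_0$ is smooth on $X^\circ$. Fix an $\frac12\omega$-psh function $\chi\le0$ that is smooth on $X^\circ$ and tends to $-\infty$ along the analytic set $X\setminus X^\circ$. For $0<\delta<1$, the function
$$(1-\delta)u_0+\delta\chi-\varphi_0-sF=s(w_0-F)+\delta(\chi-u_0)$$
attains its maximum on $X^\circ$. At a maximum point,
$$(1-\delta)(\omega_s+dd^cu_0)\le\omega_{\varphi_0}-s\operatorname{Ric}\omega_{\varphi_0}.$$
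The trace of the right side with respect to $\omega_{\varphi_0}$ is $n-s\bar S$. At that point, the arithmetic–geometric mean inequality gives
$$(1-\delta)^ne^{w_0-F}\le\frac V{V_s}\Big(1-\frac{s\bar S}n\Big)^n=1+O(s^2).$$
Hence, everywhere on $X^\circ$,
$$s(w_0-F)+\delta(\chi-u_0)\le s\big(Cs^2-n\log(1-\delta)\big)+\delta\|u_0\|_\infty .$$
Letting $\delta\to0$ gives $w_0\le F+Cs^2$. Both $e^{w_0}$ and $e^F$ are probability densities, so the lemma follows. $\square$

Let $\varphi_0$ be as in Lemma 7.2. We must show that $M(\varphi_1)\ge M(\varphi_0)$ for every $\varphi_1$ of finite entropy. By truncating its density above and below and using (P2), we may assume that $\varphi_1$ has bounded log density.

Let $\varphi_t$ be the geodesic from $\varphi_0$ to $\varphi_1$. Let $u_t$ be the geodesic from $T_s\varphi_0$ to $T_s\varphi_1$, and put $w_t=(u_t-\varphi_t)/s$. Both geodesics are convex and Lipschitz in $t$, so they have bounded right derivatives $\dot\varphi_0,\dot u_0$. Proposition 4.2(b) gives
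$$\mathrm{MA}_s(u_t)\le e^{w_t}\mu\le e^{C_st}e^{w_0}\mu .$$
This has two consequences. First, $\mathrm{MA}_s(u_t)\to e^{w_0}\mu$ in total variation as $t\to0$. Second, $\int e^{w_t}d\mu\ge1=\int e^{w_0}d\mu$, so $\int(\dot u_0-\dot\varphi_0)e^{w_0}d\mu\ge0$.

The energies are affine along geodesics, so (2.1) yields
$$E_s(u_1)-E_s(u_0)\ge\int\dot u_0\,e^{w_0}d\mu\ge\int\dot\varphi_0\,e^{w_0}d\mu,\qquad E(\varphi_1)-E(\varphi_0)\le\int\dot\varphi_0\,e^Fd\mu .$$
By Lemma 7.2,
$$\mathcal F_s(\varphi_1)-\mathcal F_s(\varphi_0)\ge\frac1s\int\dot\varphi_0\,(e^{w_0}-e^F)\,d\mu\ge-Cs .$$
Let $s\to0$ and apply Lemma 7.1. This proves Theorem A(2). The final assertions of Theorem A follow because $G$ preserves the set of singular cscK metrics in $[\omega]$. $\square$

## 8. Proof of Corollary C

Pullback of currents defines an action of $G$ on $\{E=0\}$ by $d_1$-isometries. By the cocycle property of the K-energy, $M(g\cdot\psi)-M(\psi)$ is independent of $\psi$ and additive in $g$ (see [BJT, §3.8]). Since $M$ is bounded below, it is $G$-invariant.

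**Part (1).** For $g\in G$, Theorem A(1) gives $g^*\omega_\varphi=\exp(\xi)^*\omega_\varphi$ with $J\xi\in\mathfrak k$. Hence $G=K\exp(J\mathfrak k)$.

To prove that $K$ is compact, rescale so that $\alpha=\omega-\theta$ is Kähler, and put $u=T\varphi$. For $g\in K$, write $g^*\omega=\omega+dd^ca$ and $g^*\mu=e^{-b}\mu$, with $a$ normalized by $\varphi\circ g+a=\varphi$. Then $u\circ g+a-b$ solves the equation defining $T\varphi$, so it equals $u$. Hence
$$g^*\alpha=\alpha+dd^c(u-u\circ g),\qquad|u-u\circ g|\le\operatorname{osc}u.\tag{8.1}$$

Suppose the derivatives of the maps $g\circ\pi:(Y,\omega_Y)\to(X,\alpha)$, $g\in K$, are unbounded. Rescale coordinate discs at points and in directions where the derivative is maximal, as in Brody's lemma. In the limit we get a nonconstant holomorphic map $f:\mathbb C\to X$. By (8.1), $f^*\alpha=dd^cv$ for a bounded subharmonic function $v$ on $\mathbb C$. Such a $v$ is constant, which is a contradiction.

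Thus every sequence in $K$ has a subsequence that converges uniformly, together with its inverses. Since $K$ is closed, it is compact.

Finitely many cosets of the connected subgroup with Lie algebra $\mathfrak k+J\mathfrak k$ now cover $G$. So $\operatorname{Lie}G=\mathfrak k+J\mathfrak k$. This is a quotient of $\mathfrak k\otimes\mathbb C$, hence reductive.

**Part (2).** We use the argument of Darvas–Rubinstein [DR]. Normalize $E(\varphi)=0$ and put $d(\psi)=\inf_gd_1(\psi,g\cdot\varphi)$. If the assertion fails, there are $\psi_j$ with $d(\psi_j)\to\infty$ and $M(\psi_j)/d(\psi_j)\to0$. After translating by $G$, we may assume $d_1(\psi_j,\varphi)\le d(\psi_j)+\frac12$.

Let $\psi_j'$ be the point at distance $1$ from $\varphi$ on the geodesic to $\psi_j$. By convexity, $M(\psi_j')\to M(\varphi)$. By (P1) and (P2), a subsequence of $\psi_j'$ converges to a minimizer. By Theorem A(1), this minimizer is $g\cdot\varphi$ for some $g\in G$. Then
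$$d(\psi_j)\le d_1(\psi_j,\psi_j')+o(1)\le d(\psi_j)-\tfrac12+o(1),$$
a contradiction. $\square$
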